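\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\l{\lambda}
\def\p{\partial}
\def\fu{\mathfrak{u}}
\def\ft{\mathfrak{t}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\co{\mathcal{O}}
\def\cl{\mathcal{L}}
\def\cf{\mathcal{F}}
\def\st{\mathbf{s}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Long time behavior of periodic wave maps]{Long time behavior of periodic wave maps into symmetric spaces}
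\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic finite energy wave map from $S^1\times\R$ to any compact symmetric space approaches almost periodic wave maps, in the energy norm, as $t\to\pm\infty$. It is recovered from either limit by a finite or infinite sequence of B\"acklund transformations. For the targets $S^2$ and $S^3$ this holds whenever the characteristic curves do not backtrack. In particular, every finite energy solution of the sine-Gordon equation on the circle is asymptotically almost periodic. Backtracking is a real obstruction: in every non-flat compact symmetric space we construct smooth wave maps that send part of their energy to infinite frequency, with $H^r$ norm at least $c|t|^{(r-1)/3}$ for all $r>1$. Finally, we show that every non-flat compact Riemannian manifold receives a smooth periodic wave map whose $C^k$ norm grows like $|t|^{k-1}$, the fastest possible rate.
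\end{abstract}

\maketitle

\section{Introduction}

Let $S^1=\R/2\pi\Z$, and let $N$ be a compact connected Riemannian manifold. A \emph{periodic wave map} is a critical point $s:S^1\times\R\to N$ of
$$\frac12\iint |s_t|^2-|s_x|^2\ dx\,dt.$$
These maps are the orbits of a global flow on the \emph{energy space} of pairs $(s,s_t)\in H^1\times L^2$ (cf.\ \cite{Gu,KT}). When the target is a compact Lie group, put
$$\xi=\frac{x+t}2,\quad \eta=\frac{x-t}2,\qquad A=\frac12s^{-1}s_\xi,\quad B=\frac12s^{-1}s_\eta.$$
The equation then says that the Lax pair
\begin{equation}\label{lax}
\Omega_\l=(1-\l)A\,d\xi+(1-\l^{-1})B\,d\eta
\end{equation}
is flat for every $\l\neq0$ (\cite{Poh,ZM}). Through the Cartan embedding, this also covers compact symmetric spaces.

One expects the solutions of an integrable equation on the circle to be almost periodic in time. This is true for KdV \cite{MT}, and G\'erard and Lenzmann recently proved it for half-wave maps \cite{GL}. It is false for wave maps. Shatah and Strauss \cite{SS} found orbits homoclinic to closed geodesics of $S^2$, and Terng and Uhlenbeck \cite{TU} used B\"acklund transformations to construct such orbits in compact symmetric spaces. These are special solutions, and they leave open what the other solutions do.

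We call a wave map \emph{almost periodic} if $t\mapsto(s,s_t)(\cdot,t)$ is a Bohr almost periodic function with values in $H^1\times L^2$. We call $s$ \emph{asymptotically almost periodic} if there are almost periodic wave maps $s_+$ and $s_-$ such that
$$\|(s-s_\pm)(\cdot,t)\|_{H^1}+\|\p_t(s-s_\pm)(\cdot,t)\|_{L^2}\to0\quad\text{as }t\to\pm\infty.$$
In this paper we introduce a conserved condition, \emph{tautness}, which says that the discriminant of the monodromy of \eqref{lax} has the largest possible exponential type at $\l=0$ and $\l=\infty$. Our main result, Theorem \ref{main}, is that every taut finite energy wave map is asymptotically almost periodic. Such a map is also obtained from $s_\pm$ by B\"acklund transformations (Theorem \ref{back}). So the mechanism used in \cite{TU} accounts for all the non-recurrent behavior of taut maps. We deduce that the following are asymptotically almost periodic:
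\begin{enumerate}
\item wave maps into any compact symmetric space, for a dense $G_\delta$ set of finite energy data and an open dense set of smooth data (Theorem \ref{generic});
\item all finite energy wave maps into $S^2$ or $S^3$ whose characteristic curves do not backtrack, for example all $C^1$ wave maps with $s_x\pm s_t$ nowhere zero at $t=0$ (Theorem \ref{sphere});
\item all finite energy solutions of the sine-Gordon equation (SGE) on the circle (Theorem \ref{sge}).
\end{enumerate}
The data may be large, and the spectral curve may have infinite genus and arbitrary singularities. The closest earlier results that we know concern the SGE. Its isospectral sets were studied by McKean \cite{McK} and, in finite genus, by Ercolani and Forest \cite{EF}. Homoclinic orbits were attached to non-real double points in \cite{EFM}.

The proof does not use action-angle variables. We compare the trivialization of \eqref{lax} at time $2\pi n$ with the $n$-th power of the monodromy along each of the two characteristics. The maximum principle on the spectral curve turns the two comparisons into a bound that is uniform in $n$. A Liouville argument then shows that each limit is determined by countably many phases. The functions we bound are Baker--Akhiezer functions. The idea of replacing the Jacobian by a character group, and asymptotic expansions by the Smirnov maximum principle, comes from the work of Sodin and Yuditskii \cite{SY} on self-adjoint operators.

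Some hypothesis is needed, even for small smooth data. We show that a pulse in $S^2$ that runs out along a geodesic and back is coiled up by a traveling wave along a small circle. Its energy escapes to infinite frequency, and all Sobolev norms above the energy norm grow at least like a power of $t$ (Theorem \ref{cascade}). A variant of the construction gives derivatives growing at the maximal rate in every non-flat compact target (Theorem \ref{riem}). The search for such orbits in Hamiltonian equations goes back to Bourgain \cite{Bo}. They are known, for instance, for the cubic Szeg\H o equation \cite{GG} and the cubic half-wave equation \cite{Ch}. We know of no earlier example for periodic wave maps. We do not determine the behavior of every wave map that fails to be taut.

The plan of the paper is the following. In section 2 we define taut wave maps, and in section 3 we prove that their orbits are precompact. In section 4 we obtain the uniform bound on the spectral curve. Section 5 contains the main theorem, and section 6 its interpretation by B\"acklund transformations. In section 7 we treat $S^2$, $S^3$ and the SGE, and in section 8 general symmetric spaces. The solutions with growing norms are constructed in sections 9 and 10.

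\section{The monodromy and its discriminant}\label{mono}

Let $U\subset U(d)$ be a compact connected Lie group with Lie algebra $\fu$, complexification $G\subset GL(d,\C)$, and maximal torus $T$ with Lie algebra $\ft$. We write $\|\cdot\|$ for the operator norm. The wave map equation is
\begin{equation}\label{wm}
A_\eta=-B_\xi=[A,B].
\end{equation}
To include the SGE we allow a twist. We fix $h\in U$, and in sections 2--7 a wave map means a map $s:\R^2\to U$ that satisfies \eqref{wm} and
$$(A,B)(x+2\pi,t)=\Ad(h)(A,B)(x,t).$$
Its state at time $t$ is
$$\st(t)=(s(0,t),A(\cdot,t),B(\cdot,t))\in U\times L^2([0,2\pi],\fu)^2.$$
For $h=I$, the maps that are periodic in $x$ form a closed invariant subset, which is the energy space with its usual topology.

We recall the standard existence theory (cf.\ \cite{KT}). On a small characteristic square, \eqref{wm} is solved by iteration in the norm
$$\big\|\sup\nolimits_\eta\|A\|\big\|_{L^2_\xi}+\big\|\sup\nolimits_\xi\|B\|\big\|_{L^2_\eta}.$$
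By \eqref{wm}, the adjoint orbit of $A$ depends only on $\xi$, and that of $B$ only on $\eta$. Hence the solution is global and the flow is continuous. Smooth solutions are dense, and the identities below extend from them by continuity.

Let $E(x,t,\l)$ be the trivialization of the Lax pair: $E^{-1}dE=\Omega_\l$ and $E(0,0,\l)=I$. It is holomorphic in $\l\in\C^*$, and satisfies
\begin{equation}\label{real}
E(\bar\l)^*E(\l)=I,\qquad E(1)=I,\qquad s=s(0,0)E(-1).
\end{equation}
The \emph{monodromy} is $M(\l)=E(2\pi,0,\l)h\in G$. We have
$$E(x+2\pi,t)=ME(x,t)h^{-1}.$$
If the origin is moved to a point $p$, then $M$ is replaced by $E(p)^{-1}ME(p)$.

The Weyl discriminant is the class function $D$ on $G$ defined by
$$\det(z+1-\Ad g)=D(g)z^{\dim T}+O(z^{\dim T+1}).$$
If $D(g)\ne0$, then $g$ is conjugate to an element of $T^\C$ whose centralizer has Lie algebra $\ft_\C$. The function $D(M(\l))$ does not depend on the origin. For $a\in\fu$, let $\nu(a)$ be the sum of the positive eigenvalues of $i\ad a$. This is half the trace norm of $\ad a$, so it is convex and invariant. The numbers
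$$\ell_\infty=\frac12\int_0^{2\pi}\nu(A)\,dx,\qquad \ell_0=\frac12\int_0^{2\pi}\nu(B)\,dx$$
are therefore conserved.

On the upper half plane $\HH$ we use the positive harmonic functions
$$y=\operatorname{Im}\l,\qquad y'=\operatorname{Im}(-1/\l)=y/|\l|^2.$$
The Hermitian part of $\Omega_\l$ is $-iyA\,d\xi+iy'B\,d\eta$. On the full exterior algebra $\Lambda\fu_\C$, the largest eigenvalue of $\pm i\ad a$ is $\nu(a)$. So Gronwall's inequality gives
\begin{equation}\label{minors}
\|\Lambda\Ad M(\l)\|\le e^{\ell_\infty y+\ell_0y'}.
\end{equation}
Since $D(M)$ is a linear combination of minors of $\Ad M$, the conserved function
$$b(\l)=D(M(\l))\exp(i\ell_\infty\l-i\ell_0/\l)$$
satisfies $|b|\le C_0$ on $\HH$, where $C_0$ depends only on $U$.

\begin{defn}
The wave map $s$ is \emph{taut} if there is no $\epsilon>0$ for which $e^{\epsilon y}b$ or $e^{\epsilon y'}b$ is bounded on $\HH$.
\end{defn}

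We use the canonical factorization \cite[Chapter II]{Ga}. If $f\not\equiv0$ is holomorphic on $\C^*$ and bounded on $\HH$, then
\begin{equation}\label{factor}
f=\beta\,e^{ic\l-ic'/\l}f_o,
\end{equation}
where $\beta$ is a Blaschke product, $f_o$ is outer with $\sup|f_o|=\sup|f|$, and $c,c'\ge0$. The numbers $c,c'$ are the largest for which $e^{cy}f$ and $e^{c'y'}f$ are bounded. Thus $s$ is taut exactly when $b$ is a Blaschke product times an outer function.

\begin{lem}\label{smirnov}
Let $s$ be taut, and let $R$ be a matrix function, holomorphic near $\HH\cup\R^*$ and unitary on $\R^*$. If $b^kR$ is bounded on $\HH$ for some $k$, then $\|R\|\le1$ on $\HH$. If $R^{-1}$ satisfies the same hypotheses, then $R$ is constant.
\end{lem}

\begin{proof}
Write $b=\beta b_o$. Dividing $b^kR$ by $\beta^k$ shows that $b_o^kR$ is bounded. So $R$ is in the Smirnov class, and is bounded by its boundary values. If also $\|R^{-1}\|\le1$, then $R$ is holomorphic and unitary on $\HH$, hence constant.
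\end{proof}

\begin{lem}\label{proj}
There are a constant $C$ and an integer $m$, depending only on $U\subset U(d)$, with the following property. If $\l\in\HH$ and $b(\l)\ne0$, then $M(\l)$ is diagonalizable, and each of its spectral projections on $\C^d$ satisfies $\|\Pi\|\le C|b(\l)|^{-m}$.
\end{lem}

\begin{proof}
Let $\Pi_0$ be the spectral projection of $\Ad M$ for the eigenvalue $1$. The coefficient of $z^{\dim T-1}$ in the adjugate of $z+1-\Ad M$ is $D(M)\Pi_0$. Its entries are linear combinations of minors, so $\|\Pi_0\|\le C/|b|$ by \eqref{minors}.

Mostow's decomposition $G=U\exp(i\ft^\perp)\exp(i\ft)$ \cite{Mo} shows that $M$ is conjugate under $U$ to $e^{i\rho Y}g\,e^{-i\rho Y}$, with $g\in T^\C$, $\rho\ge0$, and $Y$ a unit vector in $\ft^\perp$. The spectral projections of $g$ are orthogonal, so $\|\Pi\|\le e^{C\rho}$.

We bound $\rho$ by the convexity argument of Kempf and Ness. Let $P$ be the orthogonal projection onto $\ft_\C$, and put
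$$\phi(\rho)=\log\|e^{i\rho\ad Y}Pe^{-i\rho\ad Y}\|_{HS}^2.$$
This is the logarithm of a positive sum of exponentials, so it is convex. We have $\phi'(0)=0$. Also $\phi''(0)>0$, because $[Y,\ft]$ is a non-zero subspace of $\ft^\perp$, so that $[\ad Y,P]\ne0$. By compactness $\phi'(1)\ge c>0$, uniformly in $Y$. Hence $\|\Pi_0\|_{HS}^2=e^{\phi(\rho)}\ge e^{c(\rho-1)}$, and $\|\Pi\|$ is bounded by a constant times a power of $\|\Pi_0\|$.
\end{proof}

\section{Compactness of orbits}

We first show that a taut wave map loses no energy to high frequencies.

\begin{prop}\label{compact}
If $s$ is taut, then $\{\st(t)\mid t\in\R\}$ is precompact.
\end{prop}

\begin{proof}
Since the flow is continuous, it is enough to consider times $t_j\in2\pi\Z$. Then $A(x,t_j)$ lies on the adjoint orbit of $A(x,0)$, and similarly for $B$. Pass to a subsequence along which $s(0,t_j)$ converges and $(A,B)(\cdot,t_j)$ converges weakly to $(\hat A,\hat B)$. By Mazur's lemma, $\hat A(x)$ lies in the convex hull of the orbit of $A(x,0)$ for almost every $x$. In particular $\nu(\hat A(x))\le\nu(A(x,0))$, and the same holds for $B$.

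The solution of a linear ODE is continuous under weak $L^2$ convergence of the coefficients. So the monodromy of $(\hat A,\hat B)$ has the same discriminant as $M$. Applying \eqref{minors} to $(\hat A,\hat B)$ gives
$$|b|\le C_0\exp\big(-(\ell_\infty-\hat\ell_\infty)y-(\ell_0-\hat\ell_0)y'\big).$$
Since $s$ is taut, $\nu(\hat A(x))=\nu(A(x,0))$ almost everywhere.

Let $a$ and $\hat a$ be the conjugates of $A(x,0)$ and $\hat A(x)$ in the closed Weyl chamber. By Kostant's convexity theorem \cite{Ko}, $\hat a$ is in the convex hull of the Weyl orbit of $a$. So $a-\hat a$ is a non-negative combination of simple coroots. On the chamber, $\nu$ is the sum of the positive roots, and this linear form equals $2$ on each simple coroot. Therefore $\hat a=a$. It follows that $\hat A$ and $A(\cdot,t_j)$ have the same $L^2$ norm, so the convergence is strong. The same argument applies to $B$.
\end{proof}

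\section{The spectral curve}\label{curve}

In this section $s$ is taut. We remove the exponential growth from
$$E_n(\l)=E(0,2\pi n,\l),\qquad n\in\Z.$$

Let $\Sigma$ be the normalization of the reduced curve
$$\{(\l,\mu)\in\HH\times\C\mid\det(\mu-M(\l))=0\}.$$
It is a finite branched cover of $\HH$, possibly disconnected. Let $Z\subset\HH$ be the discrete set where $b=0$ or the number of distinct eigenvalues drops. Over $\HH\setminus Z$, the spectral projection $\Pi$ of $M(\l)$ for the eigenvalue $\mu$ is a holomorphic function on $\Sigma$. By Lemma \ref{proj}, $b^m\Pi$ extends to a bounded holomorphic function on all of $\Sigma$.

The function $f=\log|\mu|$ is harmonic on $\Sigma$, and $|f|\le C(y+y')$ by Gronwall's inequality. Hence
$$\max(-Cy,\ f-Cy')\le\min(Cy,\ f+Cy').$$
The left side is subharmonic and the right side is superharmonic. So the least harmonic majorant $f_\infty$ of the left side lies between them. This gives a splitting into harmonic functions
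\begin{equation}\label{split}
\log|\mu|=f_\infty+f_0,\qquad |f_\infty|\le Cy,\quad|f_0|\le Cy'.
\end{equation}

\begin{prop}\label{bound}
There is a constant $C$ such that, on $\Sigma$ and for all $n\in\Z$,
$$\|b^m\Pi E_n\|\le Ce^{n(f_\infty-f_0)},\qquad\|b^mE_n^{-1}\Pi\|\le Ce^{-n(f_\infty-f_0)}.$$
\end{prop}

\begin{proof}
The point $(0,2\pi n)$ is joined to $(2\pi n,0)$ by a segment on which $\xi$ is constant, and to $(-2\pi n,0)$ by one on which $\eta$ is constant. Integrating $\Omega_\l$ along them gives
$$E_n=M^nF_n'=M^{-n}F_n,\qquad\|(F_n')^{\pm1}\|\le e^{C|n|y'},\quad\|F_n^{\pm1}\|\le e^{C|n|y}.$$
The function $w=\log\|b^m\Pi E_n\|-n(f_\infty-f_0)$ is subharmonic on $\Sigma$. Let $C_1=\log\sup\|b^m\Pi\|$. Since $\Pi M=\mu\Pi$, the two factorizations give
$$w\le C_1+2nf_0+C|n|y',\qquad w\le C_1-2nf_\infty+C|n|y.$$
By \eqref{split}, $w\le C_1+C'|n|\min(y,y')$. But $\min(y,y')\to0$ as $\l$ leaves the compact subsets of $\HH$, and $\Sigma\to\HH$ is proper. So $w\le C_1$ by the maximum principle. The second inequality is proved in the same way from the inverses of the two factorizations.
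\end{proof}

On each component of $\Sigma$ choose a multivalued holomorphic function $\gamma$ with
$$\operatorname{Re}\gamma=f_\infty-f_0.$$
Two determinations of $\gamma$ differ by $i\omega$, where $\omega$ lies in a countable set of real numbers that we call the \emph{periods}.

Cover $\HH\cup\R^*$ by countably many discs in $\C^*$, of two kinds. A disc of the first kind lies in $\HH$ and meets $Z$ at most in its center. Its preimage in $\Sigma$ is a disjoint union of discs. A disc of the second kind has a real center, and is so small that the eigenvalues and spectral projections of $M$ continue holomorphically to it. Such discs exist by Rellich's theorem \cite[Theorem II.1.10]{Ka}, because $M$ is unitary on $\R^*$. Since $f_\infty-f_0$ tends to zero at $\R^*$, each determination of $\gamma$ over the upper half of such a disc extends by reflection, and is imaginary on the real axis.

On each disc fix a determination of $\gamma$ on every component above it, and set
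$$X(\l)=\sum_{\text{sheets}}\gamma\,\Pi,\qquad\Psi_n=e^{-nX}E_n=\sum_{\text{sheets}}e^{-n\gamma}\,\Pi E_n.$$
By Proposition \ref{bound}, with a constant independent of $n$ and of the disc,
\begin{equation}\label{psi}
\|\Psi_n^{\pm1}\|\le C|b|^{-m}\quad\text{at points of }\HH.
\end{equation}
On a disc of the second kind, $X$ is holomorphic, and skew-Hermitian for real $\l$. So $\Psi_n(\bar\l)^*\Psi_n(\l)=I$ there. Then \eqref{psi} bounds $\Psi_n^{\pm1}$ on every concentric circle that avoids the zeros of $b$, and hence inside it. Thus the families $b^m\Psi_n^{\pm1}$ are normal on discs of the first kind, and the families $\Psi_n^{\pm1}$ are normal on discs of the second kind.

\section{Asymptotically almost periodic wave maps}

We now identify the limits of the $\Psi_n$. The singular points of the spectral curve are handled by the following fact from linear algebra. This is the only step that distinguishes $t\to+\infty$ from $t\to-\infty$.

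\begin{lem}\label{grass}
Let $P$ be an automorphism of a finite dimensional complex vector space, and $L$ a subspace. Suppose that $n_j,n_j'\to+\infty$, and that $(z/|z|)^{n_j-n_j'}\to1$ for every eigenvalue $z$ of $P$. Then $\dist(P^{n_j}L,P^{n_j'}L)\to0$ in the Grassmannian.
\end{lem}

\begin{proof}
By the Pl\"ucker embedding we may assume $L=\C v$. The Jordan form gives $\rho>0$ and $k\ge0$ such that
$$\rho^{-n}n^{-k}P^nv=\sum_{|z|=\rho}(z/\rho)^nv_z+o(1)\quad\text{as }n\to+\infty.$$
Here the $v_z$ lie in distinct eigenspaces and are not all zero. So the sum stays away from zero, and the lemma follows.
\end{proof}

Given a countable set $\cf\subset\R$, we call a sequence of integers $k_j$ \emph{$\cf$-null} if $e^{ik_j\omega}\to1$ for all $\omega\in\cf$.

\begin{prop}\label{phases}
Let $s$ be taut and $(x,t)\in\R^2$. There is a countable set $\cf$ such that
$$s(x,t+2\pi n_j)-s(x,t+2\pi n_j')\to0$$
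whenever $n_j,n_j'\to+\infty$ and $n_j-n_j'$ is $\cf$-null.
\end{prop}

\begin{proof}
After moving the origin we may assume $(x,t)=(0,0)$.

Consider a disc of the first kind with center $z$. Let $\zeta=\l-z$, let $k$ be the order of $b^m$ at $z$, and let $\co$ be the ring of holomorphic germs at $z$. The matrices $e^{nX}$ have poles of order at most $k$, while $E_n$ is holomorphic and invertible. So
$$L_n:=\Psi_n\co^d=e^{-nX}\co^d\quad\text{satisfies}\quad\zeta^k\co^d\subset L_n\subset\zeta^{-k}\co^d.$$
The module $\cl=\sum_{n\in\Z}L_n$ is invariant under $e^{\pm X}$, and $\zeta^{2k}\co^d\subset\zeta^{2k}\cl\subset L_n$. Hence $e^{-X}$ induces an automorphism $P_z$ of the finite dimensional space $V_z=\cl/\zeta^{2k}\cl$. The image of $L_n$ in $V_z$ is $P_z^n$ applied to the image of $L_0$.

Let $\cf$ consist of the periods, the arguments of the eigenvalues of all the $P_z$, and the eigenvalues of $-iX(1)$ and $-iX(-1)$, taken on fixed discs containing $\pm1$. It is enough to prove the assertion along a further subsequence of any subsequence. So we may assume that $\Psi_{n_j}^{\pm1}$ and $\Psi_{n_j'}^{\pm1}$ converge locally uniformly on every disc, except possibly at the centers of those of the first kind. Put
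$$R_j=\Psi_{n_j}^{-1}\Psi_{n_j'}=\sum_{\text{sheets}}e^{(n_j-n_j')\gamma}E_{n_j}^{-1}\Pi E_{n_j'}.$$
By Proposition \ref{bound}, each term is bounded by $C|b|^{-2m}$. A change of determination multiplies it by $e^{i(n_j-n_j')\omega}$ for a period $\omega$, and this factor tends to $1$. So the local limits of $R_j$ fit together to a single meromorphic function $R$ near $\HH\cup\R^*$. It is unitary on $\R^*$, and $b^{2m}R$ is bounded on $\HH$.

We claim that $R$ has no poles. Fix a center $z$ and a vector $v\in\C^d$. The germs $\Psi_{n_j'}v\in L_{n_j'}$ have bounded images in $V_z$. By Lemma \ref{grass} there are vector valued Laurent polynomials $\delta_j$ in $\zeta$, of bounded degree, such that
$$\delta_j\to0,\qquad\Psi_{n_j'}v+\delta_j\in L_{n_j}.$$
Then $R_jv+\Psi_{n_j}^{-1}\delta_j$ is holomorphic on the disc, and converges to $Rv$ on a circle about $z$. This proves the claim.

Exchanging $n_j$ and $n_j'$ shows that $R^{-1}$ has the same properties. By Lemma \ref{smirnov}, $R$ is constant. Since $R_j(1)=e^{(n_j-n_j')X(1)}\to I$, the constant is $I$. Since also $e^{(n_j-n_j')X(-1)}\to I$, evaluation at $\l=-1$ gives $E_{n_j}(-1)^{-1}E_{n_j'}(-1)\to I$. Now use \eqref{real}.
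\end{proof}

\begin{thm}\label{main}
Let $s$ be a taut finite energy wave map into a compact connected Lie group. Then there are unique wave maps $s_+$ and $s_-$ such that $\st_\pm(t)$ is almost periodic and
$$\dist(\st(t),\st_\pm(t))\to0\quad\text{as }t\to\pm\infty.$$
They are taut and have the same energy as $s$. If $s$ is periodic in $x$, so are $s_\pm$.
\end{thm}

\begin{proof}
We treat $t\to+\infty$. For $t\to-\infty$ one applies Lemma \ref{grass} to $P_z^{-1}$.

Let $\cf$ be the union of the sets given by Proposition \ref{phases} for all points with rational coordinates. Suppose $n_j,n_j'\to+\infty$ and $n_j-n_j'$ is $\cf$-null. If $\st(2\pi n_j)$ and $\st(2\pi n_j')$ both converge, then the wave maps with the limiting data agree on a dense set, so the two limits are equal. By Proposition \ref{compact} we conclude that
\begin{equation}\label{cauchy}
\dist(\st(2\pi n_j),\st(2\pi n_j'))\to0.
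\end{equation}

The next step uses only \eqref{cauchy}, precompactness, and the continuity of the flow $\varphi_t$. Let $\alpha=(e^{i\omega})_{\omega\in\cf}$, and let $\Gamma$ be the compact group that it generates in $U(1)^\cf$. Every $\chi\in\Gamma$ is the limit of a sequence $\alpha^{n_j}$ with $n_j\to+\infty$. By \eqref{cauchy}, $\psi(\chi)=\lim\st(2\pi n_j)$ exists and depends only on $\chi$. A diagonal argument shows that $\psi$ is continuous. It follows that
$$\dist(\st(2\pi n),\psi(\alpha^n))\to0,\qquad\varphi_{2\pi}\psi(\chi)=\psi(\alpha\chi).$$
So $(\chi,t)\mapsto\varphi_t\psi(\chi)$ is a continuous function on the compact group $(\Gamma\times\R)/\Z(\alpha^{-1},2\pi)$. Its restriction $\st_+(t)=\varphi_t\psi(1)$ to a one-parameter subgroup is almost periodic. The flow is uniformly continuous on compact sets, so $\dist(\st(t),\st_+(t))\to0$.

Two almost periodic functions that are asymptotic are equal, which gives uniqueness. The function $b$, the energy, and periodicity in $x$ all pass to strong limits.
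\end{proof}

\section{B\"acklund transformations}

We show that $s$ can be rebuilt from either of its limits. The B\"acklund transformations of \cite{TU} replace a trivialization $E$ by $gE\tilde g^{-1}$. Here $g$ is a simple element
$$g_{z,\pi}(\l)=\pi+\frac{\l-z}{\l-\bar z}\,\pi^\perp,$$
$\pi$ is a Hermitian projection, and $\tilde g$ is a simple element that depends on $(x,t)$. By a \emph{product of simple elements} we mean a finite or convergent infinite product of them, with constant unitary factors allowed.

\begin{thm}\label{back}
Let $s$ be taut, and let $E_+$ be the trivialization of $s_+$. Then
$$E(x,t,\l)=g(\l)E_+(x,t,\l)\,\tilde g(x,t,\l)^{-1},$$
where $g$ and $\tilde g(x,t,\cdot)$ are products of simple elements whose poles are non-real zeros of $D(M(\l))$. The same holds for $s_-$.
\end{thm}

\begin{proof}
Let $E^{(n)}$ be the trivialization of $s(x,t+2\pi n)$. If we move the origin to $p$ and keep the same $\gamma$, then $\Psi_n$ is replaced by
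$$\Psi_{n,p}=E(p)^{-1}\Psi_nE^{(n)}(p),$$
which also satisfies \eqref{psi}. Take an $\cf$-null sequence $n_j\to+\infty$. Then $E^{(n_j)}\to E_+$. As in Proposition \ref{phases}, a subsequence of $\Psi_{n_j}$ converges to a single valued function $g$. Hence $\Psi_{n_j,p}$ converges to $\tilde g(p)=E(p)^{-1}gE_+(p)$.

Let $\beta$ be the Blaschke factor of $b$. By \eqref{psi} and Lemma \ref{smirnov}, $\beta^mg$ and $\beta^mg^{-1}$ are inner matrix functions. The product of their determinants is $\beta^{2md}$, so each determinant is a Blaschke product. By Potapov's theorem \cite{Pot}, an inner matrix function whose determinant is a Blaschke product is a product of simple elements, one for each zero of the determinant. The scalar $\beta^{-m}$ is a product of simple elements with $\pi=0$. The same argument applies to $\tilde g(p)$.
\end{proof}

\begin{cor}
Let $U=SU(d)$. If $s$ is taut and the non-real zeros of $D(M(\l))$ are simple, then $s$ itself is almost periodic.
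\end{cor}

\begin{proof}
Up to sign, $D$ is the discriminant of the characteristic polynomial. So the curve $\det(\mu-M(\l))=0$ is smooth over $\HH$, and $\gamma$ is locally a holomorphic function of $(\l,\mu)$. By the holomorphic functional calculus, $X$ has no poles. Then $\Psi_n^{\pm1}$, $g^{\pm1}$ and $\tilde g^{\pm1}$ have no poles either. Since $g(1)=\tilde g(1)=I$, Lemma \ref{smirnov} gives $E=E_+$.
\end{proof}

\section{Wave maps into $S^2$ and $S^3$}\label{spheres}

For $U=SU(2)=S^3$, and so for its equator $S^2$, tautness follows from a geometric condition. Following Hambly and Lyons \cite{HL}, we call a curve \emph{tree-like} if it factors continuously through a loop in an $\R$-tree. A curve is \emph{reduced}, or does not backtrack, if none of its non-constant subarcs is tree-like. A loop in a tree is never locally injective, so $C^1$ immersions are reduced.

The next proof recovers the length of a reduced curve from the growth of its development. This idea is due to Hambly and Lyons. It is closely related to their length conjecture, for which see \cite{Me}.

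\begin{thm}\label{sphere}
Let $s$ be a finite energy wave map into $SU(2)$. If its restrictions to the lines $\eta=0$ and $\xi=0$ are non-constant and reduced, then $s$ is taut, and hence asymptotically almost periodic. This holds in particular if $s$ is $C^1$ and $s_x\pm s_t$ have no zeros at $t=0$.
\end{thm}

If one of the two restrictions of a periodic wave map is constant, the map is a traveling wave and is periodic in time.

\begin{proof}
Consider the ring of holomorphic functions $f$ on $\C^*$ with $|f|\le Ce^{C(y+y')}$ on $\HH$. Let $\tau(f)$ be the least $\tau$ such that $|f|\le Ce^{\tau y+Cy'}$ for some $C$. By \eqref{factor},
$$\tau(f_1f_2)=\tau(f_1)+\tau(f_2),\qquad\tau(f_1+f_2)\le\max(\tau(f_1),\tau(f_2)).$$
So $-\tau$ is a real valuation on the field of fractions. For a matrix, let $\tau$ be the maximum over the entries. The group $SL(2)$ over this field acts on the Bruhat--Tits $\R$-tree, with a base point $o$ such that $\dist(F_1o,F_2o)=2\tau(F_1^{-1}F_2)$ \cite[Chapter 4]{Chi}.

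Restrict $s$ and $E$ to $\eta=0$, and put $c(\xi)=E(\xi)o$. For $\xi<\xi'$ the function $F=E(\xi)^{-1}E(\xi')$ is entire and unitary on $\R$. Its exponential type is at most $\tau(F)$. Bernstein's inequality gives $\|\p_\l F\|\le\tau(F)$ on $\R$. Comparing $F(1)$ with $F(-1)$, and using Gronwall's inequality for the upper bound, we get
\begin{equation}\label{tree}
\|s(\xi)-s(\xi')\|\le\dist(c(\xi),c(\xi'))\le2\int_\xi^{\xi'}\|A\|\,d\xi.
\end{equation}
So $c$ is continuous and $s$ factors through it. If $c(\xi)=c(\xi')$, then $s$ is tree-like on $[\xi,\xi']$, hence constant there, and so is $c$. Therefore $c$ runs monotonically along an arc of the tree, and distances along it add.

The right side of \eqref{tree} is the length of $s$ in the operator norm. Summing the first inequality over fine partitions shows that the second is an equality. The values of $E$ at $(\xi,\eta)=(n\pi,0)$ and $(n\pi,n\pi)$ differ by a factor that fixes $o$. Since $\nu(A)=2\|A\|$, we obtain $\tau(M^n)=n\ell_\infty/2$ for $n\geq1$.

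Let $\Delta=\tr M$. From $\Delta M=M^2+I$ and $\ell_\infty>0$ we get $\tau(\Delta)=\ell_\infty/2$. So $D(M)=4-\Delta^2$ has $\tau=\ell_\infty$, and $\tau(b)=0$. The same argument on the line $\xi=0$, in the variable $-1/\l$, gives the condition at $\l=0$.
\end{proof}

Next we consider the SGE
$$q_{tt}-q_{xx}=\sin q,\qquad(q,q_t)\in H^1(S^1,\R/2\pi\Z)\times L^2.$$
Let $e_1,e_2,e_3$ be the basis of $su(2)$ given by $-i/2$ times the Pauli matrices. Then $[e_1,e_2]=e_3$ cyclically, and we declare this basis orthonormal. The SGE is the flatness condition for
\begin{equation}\label{sglax}
\l a\,d\xi+(\l^{-1}e_1-q_\eta e_3)\,d\eta,\qquad a=\cos q\,e_1+\sin q\,e_2.
\end{equation}
Let $\Phi$ be its trivialization. As in \cite{Poh,TU}, $s=\Phi(-1)\Phi(1)^{-1}$ is a wave map, with
$$A=-\Ad\Phi(1)\,a,\quad B=-\Ad\Phi(1)\,e_1,\quad M=\Phi(2\pi,0,\cdot),\quad h=M(1).$$

\begin{thm}\label{sge}
For every finite energy solution $q$ of the SGE on the circle there are solutions $q_\pm$, almost periodic in $H^1\times L^2$, whose distance from $q$ in $H^1\times L^2$ tends to zero as $t\to\pm\infty$.
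\end{thm}

\begin{proof}
The maps $A$ and $B$ are continuous and nowhere zero, so $s$ is taut. From $\Phi(-\l)=e_3\Phi(\l)e_3^{-1}$ we get $\Ad\Phi(1)e_3=s^{-1}e_3$, and hence
$$\cos q=\langle A,B\rangle,\qquad\sin q=\langle[B,A],s^{-1}e_3\rangle.$$
So any two limits of time translates of $q$, taken along sequences as in \eqref{cauchy}, are equal. By the proof of Theorem \ref{main}, it remains to show that the orbit of $q$ is precompact.

We use a classical trace formula. Put $\l^{-1}=4ik$ and let $k\to+\infty$. For any data in $H^1\times L^2$,
\begin{equation}\label{trace}
e^{-2\pi k}\tr M=1-\frac1{32k}\int_0^{2\pi}(q_\eta^2+2\cos q)\,dx+o(1/k).
\end{equation}
To check it at this regularity, diagonalize $e_1$. The $dx$ component of \eqref{sglax}, minus $k$, is then
$$\operatorname{diag}(0,-2k)-\tfrac12q_\eta e_3+\tfrac12\l a,$$
with $e_3$ off-diagonal. Expand in the last two terms. The convolution operator with kernel $e^{-2kx}$, $x>0$, has norm at most $1/2k$ on $L^2$, and $2k$ times it tends strongly to the identity. So the term quadratic in $q_\eta$ in the $(1,1)$ entry is $-\frac1{32k}\int q_\eta^2+o(1/k)$, and the higher terms sum to $O(k^{-2})$. Apart from $e^{-4\pi k}$, the terms in the $(2,2)$ entry contain the two factors
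$$\int_0^{2\pi} e^{-2kx}|q_\eta|\,dx,\qquad\int_0^{2\pi} e^{-2k(2\pi-x)}|q_\eta|\,dx,$$
each of which is $o(k^{-1/2})$. Finally $\l a/2$ is $O(1/k)$, and it contributes $-\frac1{16k}\int\cos q+o(1/k)$. This proves \eqref{trace}.

The orbit is bounded by conservation of energy. Along a weakly convergent sequence of states, $\cos q$ converges uniformly, and the limit has the same $\tr M$. By \eqref{trace} the $L^2$ norm of $q_\eta$ converges to that of the limit, so $q_\eta$ converges strongly. Applying this to $q(x,-t)$ gives the same for $q_\xi$.
\end{proof}

\section{Generic wave maps into compact symmetric spaces}

In this section $h=I$. We first compute the limit of $b$ along the imaginary axis, and then show that it is generically non-zero.

Suppose that at $t=0$ the map $A$ is continuous and periodic, and that $A=\Ad(k)a$ on $[0,2\pi]$. Here $k(x)\in U$ is absolutely continuous, and $a(x)$ stays in one relatively open face of the closed Weyl chamber. Let $L$ be the centralizer of this face, $\fl$ its Lie algebra, and $D_L$ its Weyl discriminant. Put
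\begin{equation}\label{hol}
V=k^{-1}k_x+\tfrac12\Ad(k^{-1})(s^{-1}s_x),\qquad H=l(2\pi)k(2\pi)^{-1}k(0)\in L,
\end{equation}
where $l^{-1}l_x$ is the $\fl$ component of $V$ and $l(0)=I$.

\begin{prop}\label{wkb}
In this situation $|b(i\kappa)|\to|D_L(H)|$ as $\kappa\to+\infty$. The same statement holds for $B$ and $b(i/\kappa)$.
\end{prop}

\begin{proof}
At $\l=i\kappa$, the map $\tilde E=k(0)^{-1}Ek$ satisfies
$$\tilde E^{-1}\tilde E_x=-\tfrac{i\kappa}2a+V+O(1/\kappa),$$
with the error measured in $L^1$. On $\Lambda\fu_\C$ the Hermitian operator $-i\ad a$ has largest eigenvalue $\nu(a)$, with a gap below it that is uniform in $x$. The top eigenspace is $W=\Lambda^{\rm top}\fn\wedge\Lambda\fl_\C$, where $\fn$ is the sum of the positive eigenspaces in $\fu_\C$. It does not depend on $x$. Let $P$ be the orthogonal projection onto $W$. Root vectors outside $\fl_\C$ change the eigenvalue, so $PVP=V_\fl P$.

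The matrices $Y=\exp(-\frac\kappa2\int_0^x\nu(a))\,\Lambda\Ad\tilde E$ are bounded. Duhamel's formula gives
$$\|Y(x)(1-P)\|\le e^{-c\kappa x}+C\int_0^xe^{-c\kappa(x-x')}\|V(x')\|\,dx'+O(1/\kappa),$$
which tends to zero for $x>0$. The equation for $YP$ then shows that $Y(2\pi)\to(\Lambda\Ad l(2\pi))P$. Now $M$ is conjugate to $\tilde E(2\pi)k(2\pi)^{-1}k(0)$. Taking traces in each degree gives
$$e^{-\kappa\ell_\infty}\det(w-\Ad M)\to(-w)^{\dim\fn}\det(\Ad H|_\fn)\det(w-\Ad H|_\fl).$$
Set $w=1+z$ and compare the coefficients of $z^{\dim T}$. The proof for $B$ is the same.
\end{proof}

If the face is the open chamber, then $L=T$ and $D_L=1$. So we have

\begin{cor}
Let $s$ be a periodic wave map into $U$ with data in $H^2\times H^1$. If $s^{-1}(s_x\pm s_t)$ are regular elements of $\fu$ at every point of the initial circle, then $s$ is taut.
\end{cor}

Now let $N=U/K$ be a compact symmetric space, where $U$ is the identity component of the isometry group. Let $\sigma$ be the involution, and $\fu=\fk+\fp$ its eigenspace decomposition. The Cartan map $\iota(gK)=g\sigma(g)^{-1}$ is totally geodesic, and is a finite covering of a closed submanifold of $U$. So $\iota\circ s$ is a wave map when $s$ is. We call $s$ taut if $\iota\circ s$ is taut.

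\begin{thm}\label{generic}
Let $N$ be a compact symmetric space. Every taut periodic wave map into $N$ is asymptotically almost periodic. The taut data form a dense $G_\delta$ subset of the energy space, and contain an open dense subset of the smooth data.
\end{thm}

\begin{proof}
The limits of $\iota\circ s$ given by Theorem \ref{main} have values in $\iota(N)$. They are uniformly close to $\iota\circ s$ for large $\pm t$, so they lift to wave maps $s_\pm:S^1\times\R\to N$ that are asymptotic to $s$. Any sequence of time translates of $s_\pm$ has a subsequence whose projections converge uniformly in $t$ and whose values at $(0,0)$ converge. By unique path lifting, this subsequence converges uniformly in $t$. So $s_\pm$ is almost periodic by Bochner's criterion.

By \eqref{factor}, $s$ fails to be taut exactly when $|b|\le C_0e^{-y/j}$ on $\HH$, or $|b|\le C_0e^{-y'/j}$ on $\HH$, for some positive integer $j$. These conditions are closed. So the taut data form a $G_\delta$ set. Since smooth data are dense in the energy space, it remains to find an open dense set of smooth taut data.

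Let $\fa\subset\fp$ be maximal abelian, $\fa^+$ an open chamber in it, and $\fm$ its centralizer in $\fk$. The singular elements of $\fp$ form a finite union of submanifolds of codimension at least two. After a small change of $s_t$ we may therefore assume that $s_x\pm s_t$ are regular tangent vectors for all $x$. If $g(x)$ is a lift of $s(x,0)$ to $U$, then $A\in\Ad(\sigma(g))\fp$. Hence $A=\Ad(k)a$, with $k\in\sigma(g)K$ and $a\in\fa^+$ smooth. Every root of $\fu$ has a constant sign on $\fa^+$ or vanishes there. So Proposition \ref{wkb} applies, with $\fl=\fa+\fm$. Regularity together with $D_L(H)\ne0$ is an open condition. We show that it is dense. The same argument then applies to $B$, and the two conditions together imply tautness.

Let $c:[0,2\pi]\to K$ be a smooth null-homotopic loop, equal to $I$ near the ends. We replace $k$ by $kc$, keeping $a$ and $s(\cdot,0)$ fixed. This is a change of $s_t$, and it replaces $V$ by $c^{-1}c_x+\Ad(c^{-1})V$. If $c$ is compressed into a shrinking interval next to $x=0$, the new value of $H$ tends to $H(c)H$. Here $H(c)$ is the holonomy along $c$ of the connection $(c^{-1}dc)_\fm$ on $K$.

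Let $\fm^\perp$ be the complement of $\fm$ in $\fk$. By the Ambrose--Singer theorem, the elements $H(c)$ form a connected Lie group whose Lie algebra contains $[Y,Y']_\fm$ for all $Y,Y'\in\fm^\perp$. An element of $\fm$ that is orthogonal to all of these commutes with $\fm^\perp$, hence with $\fp=\fa+[\fa,\fm^\perp]$. It is zero, because the isotropy representation is faithful. So $H(c)$ takes every value in $\exp\fm$. Since $L=\exp\fm\exp\fa$ and $\exp\fa$ is central in $L$, some loop $c$ makes $D_L(H)$ non-zero.

Write this loop as a finite product $\prod\exp Y_j(x)$, where the $Y_j$ are smooth, $\fk$-valued, and zero near the ends. For the loops $\prod\exp(\epsilon Y_j)$, the number $D_L(H)$ is a real analytic function of $\epsilon$ that does not vanish at $\epsilon=1$. So it is non-zero for arbitrarily small $\epsilon$.
\end{proof}

\section{Wave maps with an energy cascade}

We construct smooth periodic wave maps into $S^2$ that backtrack and whose orbits are not precompact. The computation is of isomonodromy type. The exponent $1/3$ was suggested by the large time behavior of the rogue waves of infinite order of Bilman, Ling and Miller \cite{BLM}.

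Fix $\omega>0$, and let $q(u,v)$ be the global smooth solution of
$$q_{uv}=-\sin q,\qquad q(u,0)=\pi/2,\quad q(0,v)=\pi/2-\omega v.$$
Let $\Phi(u,v,\l)$ be the trivialization of \eqref{sglax}, with $(u,v)$ in place of $(\xi,\eta)$. Integrating in the two possible orders gives
\begin{equation}\label{two}
\Phi=e^{vJ}F=e^{\l ue_2}\tilde F,\qquad J=\l^{-1}e_1+\omega e_3.
\end{equation}
Here $F_u=\l Fa$ and $F|_{u=0}=I$, so $F$ is entire in $\l$, while $\tilde F$ is entire in $1/\l$.

\begin{lem}\label{coil}
As $|v|\to\infty$, $F(u,v,1)=I+O(|v|^{-1/3})$, uniformly for bounded $u$.
\end{lem}

\begin{proof}
Put $W=\omega(1+\omega^2\l^2)^{-1}e_2$. One checks that
$$\p_\l J=-\frac{J}{\l(1+\omega^2\l^2)}+[J,W].$$
Since $e^{-vJ}\p_\l e^{vJ}=\int_0^ve^{-v'\ad J}\p_\l J\,dv'$, this implies
$$e^{-vJ}(\p_\l+W)e^{vJ}=-\frac{vJ}{\l(1+\omega^2\l^2)}+W.$$
Let $Q=\l^2(1+\omega^2\l^2)\,\Phi^{-1}(\p_\l+W)\Phi$. The first factorization in \eqref{two} gives
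\begin{equation}\label{Q}
Q=-vF^{-1}(e_1+\omega\l e_3)F+\omega\l^2F^{-1}e_2F+\l^2(1+\omega^2\l^2)F^{-1}\p_\l F,
\end{equation}
so $Q$ is entire. Since $W$ commutes with $e_2$, the second factorization gives
$$\Phi^{-1}(\p_\l+W)\Phi=\tilde F^{-1}(ue_2+W)\tilde F+\tilde F^{-1}\p_\l\tilde F,$$
which is bounded near $\l=\infty$. Hence $Q$ is a polynomial in $\l$ of degree at most $4$.

For real $\l$, $F$ is unitary and $\|F^{-1}\p_\l F\|\le|u|$. Let $\rho=|v|^{1/3}\ge1$. Then \eqref{Q} gives $\|Q\|\le C|v|\rho$ on $[-\rho,\rho]$. So the coefficient of $\l^2$ in $Q$ is $O(|v|/\rho)$. Write
$$F^{-1}(e_1+\omega\l e_3)F=e_1+g_1\l+g_2\l^2+\cdots.$$
By \eqref{Q} that coefficient is $-vg_2+O(1)$. Therefore $g_2=O(1/\rho)$.

The equation for $F$ gives $\p_ug_1=[e_1,a]$ and $\p_ug_2=[g_1,a]$. With $w=\int_0^u\sin q\,du$ we get $g_1=(\omega+w)e_3$ and
$$g_2=-\Big(\omega w+\frac{w^2}2\Big)e_1+\Big(\int_0^u(\omega+w)\cos q\,du\Big)e_2.$$
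The function $w$ is continuous and vanishes at $u=0$. So for large $\rho$ the first component gives $w=O(1/\rho)$. The second then gives $\int_0^u\cos q\,du=O(1/\rho)$. Thus $\int_0^ua\,du=O(1/\rho)$. An integration by parts in $F=I+\int_0^uFa\,du$ finishes the proof.
\end{proof}

Define $S=\Ad\Phi(u,v,1)\,e_3$, which has values in the unit sphere of $su(2)$. Then
$$|S_u|=1,\qquad S_v=-\Ad\Phi(u,v,1)\,e_2,\qquad S_{uv}=-\cos q\ S.$$
So $S$ is a wave map into $S^2$, and it remains one when $u$ and $v$ are replaced by arbitrary smooth functions of $\xi$ and $\eta$ respectively. The curve $S(0,v)$ is a circle of radius $(1+\omega^2)^{-1/2}$. With $\kappa=2(1+\omega^2)^{-1/2}$, the traveling wave $c(\eta)=S(0,\kappa\eta)$ has period $\pi$ in $\eta$.

Let $\chi\not\equiv0$ be a smooth function with compact support in $(0,\pi)$, and set
\begin{equation}\label{pulse}
s=S\big(\chi(\xi-j\pi),\ \kappa(\eta-j\pi)\big)\quad\text{for }j\pi\le\xi\le(j+1)\pi,\quad j\in\Z.
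\end{equation}
Near the lines $\xi=j\pi$ this equals $c(\eta)$. So $s$ is a smooth wave map, and it has period $2\pi$ in $x$. At time $t$ the second argument of $S$ is $-\kappa t+O(1)$. Lemma \ref{coil} gives
$$|s-c|+|s_\eta-c_\eta|\le C|t|^{-1/3},\qquad\text{while}\quad|s_\xi|=|\chi'(\xi-j\pi)|.$$
So the $H^1$ norm of $s-c$ stays away from zero. The inequality $\|f\|_{H^1}\le\|f\|_{L^2}^{1-1/r}\|f\|_{H^r}^{1/r}$ then bounds its $H^r$ norm from below.

Taking first $\omega$ large and then $\chi$ small makes the data as close to a constant as we like in $C^\infty$. Every non-flat compact symmetric space contains a totally geodesic immersed round $2$-sphere, given by a restricted root. We have proved

\begin{thm}\label{cascade}
Let $N$ be a non-flat compact symmetric space. There are smooth periodic wave maps $s$ into $N$, with data arbitrarily close to a constant in $C^\infty$, that have the following properties.
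\begin{enumerate}
\item There is a traveling wave $c$, of strictly smaller energy than $s$, such that $\sup_x\dist(s,c)\le C|t|^{-1/3}$.
\item For every $r>1$ there is $c_r>0$ such that $\|s(\cdot,t)\|_{H^r}\ge c_r|t|^{(r-1)/3}$ for all large $|t|$.
\end{enumerate}
In particular, the orbit has no limit point in the energy space as $t\to\pm\infty$.
\end{thm}

\section{Wave maps into Riemannian manifolds}

Formula \eqref{pulse} makes sense for any compact target $N$, and we use it to characterize the flat ones. In this section $D$ denotes the covariant derivative and $R$ the curvature tensor. The wave map equation is $D_\eta s_\xi=D_\xi s_\eta=0$, and it implies
\begin{equation}\label{jets}
D_\eta D_\xi^ks_\xi=\sum_{j=0}^{k-1}D_\xi^j\big(R(s_\eta,s_\xi)D_\xi^{k-1-j}s_\xi\big).
\end{equation}

\begin{lem}\label{loop}
If $N$ is compact and not flat, there are a smooth closed curve $c$ with trivial holonomy and a parallel field $Y$ along it such that $\oint R(c',Y)Y\neq0$. The integral is taken in a parallel frame.
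\end{lem}

\begin{proof}
We work on the universal cover $\tilde N$. Let $\mathcal E$ be the bundle of symmetric bilinear maps $T\tilde N\times T\tilde N\to T\tilde N$. The equation
\begin{equation}\label{affine}
(\nabla_vQ)(Y,Y)=R(v,Y)Y
\end{equation}
defines an affine connection on $\mathcal E$. Together with the Levi-Civita connection, it has a connected holonomy group in $O(T_p\tilde N)\ltimes\mathcal E_p$. This group maps onto the Riemannian holonomy group of $\tilde N$, which is compact by the theorem of Borel and Lichnerowicz.

Suppose the lemma is false. Every piecewise smooth loop has a smooth parametrization, so this homomorphism is injective. The larger group is then compact and fixes a point of $\mathcal E_p$. Hence \eqref{affine} has a global solution $Q$.

The trace $W$ of $Q$ satisfies $\nabla W=\Ric$, so $\tilde N$ is a steady gradient Ricci soliton. By Hamilton's identity for such solitons \cite{Ha}, the scalar curvature $\rho$ satisfies
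$$\Delta\rho+W(\rho)=-2|\Ric|^2.$$
Since $\rho$ attains its minimum, the strong maximum principle shows that it is constant. Hence $\Ric=0$. By the Cheeger--Gromoll theorem \cite{CG}, $\tilde N=\R^j\times N_0$ with $N_0$ compact. The components of $Q$ tangent to $N_0$ solve \eqref{affine} on $N_0$. The curvature tensor is divergence free by the second Bianchi identity, so $\nabla^*\nabla Q=0$ on $N_0$. Integrating by parts gives $\nabla Q=0$. Then all sectional curvatures vanish, which is a contradiction.
\end{proof}

\begin{thm}\label{riem}
Let $N$ be a compact Riemannian manifold. Every smooth periodic wave map into $N$ satisfies
$$\|s(\cdot,t)\|_{C^k}\le C_k(1+|t|)^{k-1},\qquad k\ge1.$$
If $N$ is flat, these norms are bounded. If $N$ is not flat, there is a smooth periodic wave map such that, for every $k\ge2$ and all large $|t|$,
$$\|s(\cdot,t)\|_{C^k}\ge c_k|t|^{k-1},\qquad c_k>0.$$
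\end{thm}

\begin{proof}
The norms $|s_\xi|$ and $|s_\eta|$ are bounded. In each term on the right of \eqref{jets}, at most $k-1$ derivatives fall on the factors $s_\xi$, and none on $s_\eta$. By induction $|D_\xi^ks_\xi|\le C(1+|t|)^k$, and similarly for $\eta$. Mixed derivatives reduce to these by \eqref{jets}. This gives the upper bound. If $R=0$, all these quantities are bounded.

If $N$ is not flat, take $c$ and $Y$ from Lemma \ref{loop}, with period $\pi$. Let $S(u,v)$ be the wave map with characteristic data
$$S(0,v)=c(v),\qquad S(u,0)=\exp(uY(0)).$$
It is global and smooth, because $|S_u|$ and $|S_v|$ are controlled by the data. Along $u=0$ we have $S_u=Y$ and $D_vD_uS_u=R(c',Y)Y$. Hence $|D_uS_u(0,v)|\ge\delta|v|-C$ for some $\delta>0$.

Define $s$ by \eqref{pulse}, with $\kappa=1$ and with $\chi(\xi)=\xi-\pi/2$ near $\xi=\pi/2$. On the line $\xi=\pi/2$ we have
$$4D_xs_x=D_uS_u(0,\eta)+D_\eta c',\qquad\eta=\pi/2-t.$$
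This proves the lower bound for $k=2$. Since $s_x$ is bounded, the other cases follow from the interpolation inequality
$$\|s_x\|_{C^1}\le C\|s_x\|_{C^0}^{1-1/(k-1)}\|s_x\|_{C^{k-1}}^{1/(k-1)}.$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLM} D. Bilman, L. Ling and P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. \textbf{169} (2020), 671--760.

\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), 32--56.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

\bibitem{Ch} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{Chi} I. Chiswell, \emph{Introduction to $\Lambda$-trees}, World Scientific, 2001.

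\bibitem{EF} N. Ercolani and M. G. Forest, \emph{The geometry of real sine-Gordon wavetrains}, Comm. Math. Phys. \textbf{99} (1985), 1--49.

\bibitem{EFM} N. Ercolani, M. G. Forest and D. W. McLaughlin, \emph{Geometry of the modulational instability III: homoclinic orbits for the periodic sine-Gordon equation}, Physica D \textbf{43} (1990), 349--384.

\bibitem{Ga} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GL} P. G\'erard and E. Lenzmann, \emph{The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.

\bibitem{Gu} C. H. Gu, \emph{On the Cauchy problem for harmonic maps defined on two-dimensional Minkowski space}, Comm. Pure Appl. Math. \textbf{33} (1980), 727--737.

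\bibitem{HL} B. Hambly and T. Lyons, \emph{Uniqueness for the signature of a path of bounded variation and the reduced path group}, Ann. of Math. \textbf{171} (2010), 109--167.

\bibitem{Ha} R. S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995, 7--136.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KT} M. Keel and T. Tao, \emph{Local and global well-posedness of wave maps on $\R^{1+1}$ for rough data}, Internat. Math. Res. Notices (1998), no. 21, 1117--1156.

\bibitem{Ko} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 413--455.

\bibitem{McK} H. P. McKean, \emph{The sine-Gordon and sinh-Gordon equations on the circle}, Comm. Pure Appl. Math. \textbf{34} (1981), 197--257.

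\bibitem{MT} H. P. McKean and E. Trubowitz, \emph{Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points}, Comm. Pure Appl. Math. \textbf{29} (1976), 143--226.

\bibitem{Me} F. Medwed, \emph{Recovering the length of a path from its signature}, arXiv:2611.08030.

\bibitem{Mo} G. D. Mostow, \emph{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. \textbf{14} (1955), 31--54.

\bibitem{Poh} K. Pohlmeyer, \emph{Integrable Hamiltonian systems and interactions through quadratic constraints}, Comm. Math. Phys. \textbf{46} (1976), 207--221.

\bibitem{Pot} V. P. Potapov, \emph{The multiplicative structure of $J$-contractive matrix functions}, Amer. Math. Soc. Transl. (2) \textbf{15} (1960), 131--243.

\bibitem{SS} J. Shatah and W. Strauss, \emph{Breathers as homoclinic geometric wave maps}, Physica D \textbf{99} (1996), 113--133.

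\bibitem{SY} M. Sodin and P. Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. \textbf{7} (1997), 387--435.

\bibitem{TU} C.-L. Terng and K. Uhlenbeck, \emph{$1+1$ wave maps into symmetric spaces}, Comm. Anal. Geom. \textbf{12} (2004), 345--388.

\bibitem{ZM} V. E. Zakharov and A. V. Mikhailov, \emph{Relativistically invariant two-dimensional models of field theory which are integrable by means of the inverse scattering problem method}, Soviet Phys. JETP \textbf{47} (1978), 1017--1027.

\end{thebibliography}

\end{document}
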